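\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,a4}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Square integrable magnetic potentials]{Inverse problems for square integrable magnetic potentials in transversally anisotropic geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On an admissible Riemannian manifold of any dimension $n\ge3$, we show that the Cauchy data of a magnetic Schr\"odinger operator determine an $L^2$ magnetic potential with bounded imaginary part, up to gauge, together with a bounded electric potential. The same holds on conformally transversally anisotropic manifolds whose transversal ray transform is injective on $L^2$. No smallness is assumed, and the exponent $2$ is optimal for the recovery of the magnetic field. The main tool is a Carleman estimate that is allowed to fail on a controlled number of dimensions.
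\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $(M,g)$ be a compact smooth Riemannian manifold with smooth boundary, of dimension $n\ge3$. For a complex $1$-form $A$ put $d_A=d+iA$. The magnetic Schr\"odinger operator $L_{A,q}=d_{\bar A}^*d_A+q$ is given by the form
\[
\fb_{A,q}(u,v)=\int\big(\langle d_Au,\overline{d_{\bar A}v}\rangle+qu\bar v\big)\,dV,
\]
where $\langle\cdot,\cdot\rangle$ is the bilinear extension of the metric. We take $q\in L^\infty(M,\C)$ and $A$ in
\[
\mathcal A(M)=\{A\in L^2(M,T^*M\otimes\C):\ \Im A\in L^\infty\}.
\]
For real $A$, square integrability is exactly the condition that smooth functions have finite energy.

The energy space is $H_A(M)=\{u\in L^2: d_Au\in L^2\}$. It is contained in $W^{1,1}(M)$, so its elements have boundary values in $L^1(\p M)$. We say that $u\in H_A(M)$ solves $L_{A,q}u=0$ if $\fb_{A,q}(u,v)=0$ for all $v\in C_0^\infty(M^0)$, where $M^0$ is the interior. For such $u$ and for $v\in C^\infty(M)$, the number $\fb_{A,q}(u,\bar v)$ depends only on $v|_{\p M}$. Indeed, a smooth function vanishing on $\p M$ is an $H^1$ limit of uniformly bounded test functions. This defines a distribution $\mathcal N_Au$ on $\p M$, and the set of Cauchy data is
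\[
C_{g,A,q}=\{(u|_{\p M},\mathcal N_Au):\ u\in H_A(M),\ L_{A,q}u=0\}.
\]
For bounded $A$ this is the usual definition. The inverse problem asks whether $C_{g,A,q}$ determines $q$, and determines $A$ up to the gauge transformations $A\mapsto A-iF^{-1}dF$ with $F|_{\p M}=1$.

In Euclidean domains this question goes back to \cite{Sun,NSU}. Bounded potentials were treated in \cite{KU1}, and small magnetic potentials of class $W^{s,3}$, $s>0$, in three dimensions in \cite{Hab}. On manifolds, complex geometric optics solutions are available in the following geometries, introduced in \cite{DKSU,DKLS}.

\begin{defn}
The manifold $(M,g)$ is conformally transversally anisotropic if $M\subset\R\times M_0^0$ and $g=c(dt^2+g_0)$, where $(M_0,g_0)$ is a compact smooth $(n-1)$-dimensional manifold with boundary and $0<c\in C^\infty(M)$. It is admissible if $M_0$ can be chosen simple, that is, simply connected with strictly convex boundary and without conjugate points or trapped geodesics.
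\end{defn}

Smooth potentials on admissible manifolds were recovered in \cite{DKSU}, and non-simple $M_0$ were considered in \cite{DKLS,Ce}. Our starting point is the work of Krupchyk and Uhlmann \cite{KU2}. They determine $dA$ and $q$ for $A\in L^\infty$ on admissible manifolds, and $dA$ for continuous $A$ when the ray transform of $M_0$ is injective.

The smooth theory has recently been completed. Following the solution of the anisotropic Calder\'on problem in \cite{OA}, it was shown in \cite{CFKU} that smooth magnetic and electric potentials are determined on every compact connected manifold with boundary, and that so is a bounded $q$ if $A$ is smooth and known. Here we determine how much integrability of $A$ is needed in the geometries of \cite{KU2}.

\begin{thm}\label{thm1}
Let $(M,g)$ be admissible, $A^{(1)},A^{(2)}\in\mathcal A(M)$, and $q^{(1)},q^{(2)}\in L^\infty(M,\C)$. If $C_{g,A^{(1)},q^{(1)}}=C_{g,A^{(2)},q^{(2)}}$, then
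\[
q^{(1)}=q^{(2)},\qquad dA^{(1)}=dA^{(2)},\qquad A^{(1)}=A^{(2)}-iF^{-1}dF
\]
for some $F\in H^1(M)$ with $F,F^{-1}\in L^\infty(M)$ and $F|_{\p M}=1$.
\end{thm}

\textbf{Remark.} The magnetic field is not determined in $L^p$ for any $p<2$, because of the classical Aharonov--Bohm example with integer flux. Let $\Sigma$ be a sphere of codimension two in a small interior ball. Choose a smooth $F:M\setminus\Sigma\to\mathbb S^1$ which equals $1$ outside the ball, winds once around $\Sigma$, and satisfies $|dF|\le C/\operatorname{dist}(\cdot,\Sigma)$. Then $A=-iF^{-1}dF$ belongs to $L^p$ for all $p<2$, and $dA$ is a nonzero measure on $\Sigma$. Define the equation using test functions that vanish near $\Sigma$. Since $\Sigma$ has capacity zero, $u\mapsto Fu$ identifies the finite energy solutions with those for $A=0$. Thus the Cauchy data agree.

To state the result for non-simple $M_0$, let $\mathcal G$ be the set of non-tangential geodesics. These are the unit speed geodesics $\gamma:[0,r_\gamma]\to M_0$ which meet $\p M_0$ exactly at their endpoints, and transversally there. The set $\mathcal G$ is open in the inward unit sphere bundle over $\p M_0$, and we give it the Santal\'o measure. For a function $f$ and a $1$-form $\alpha$ in $L^2$, the ray transform
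\[
I(f,\alpha)(\gamma)=\int_0^{r_\gamma}\big(f(\gamma(r))+\alpha(\dot\gamma(r))\big)\,dr
\]
is defined for almost every $\gamma\in\mathcal G$.

\textbf{Assumption 1.} \textit{If $f,\alpha\in L^2$ are compactly supported in $M_0^0$ and $I(f,\alpha)=0$ almost everywhere on $\mathcal G$, then $f=0$ and $\alpha=dp$ with $p\in H_0^1(M_0)$.}

\begin{thm}\label{thm2}
The conclusion of Theorem \ref{thm1} holds on every conformally transversally anisotropic manifold whose transversal manifold satisfies Assumption 1.
\end{thm}

Reversing the geodesics separates $f$ from $\alpha$, so simple manifolds satisfy Assumption 1 by the $L^2$ injectivity results of \cite{SU}. Hence Theorem \ref{thm1} is a case of Theorem \ref{thm2}. Further examples, with strictly convex boundary, are manifolds of dimension at least three with a strictly convex foliation of full measure \cite{UV,SUV}, and manifolds with hyperbolic trapped set and no conjugate points \cite{Gu}. We do not know whether Assumption 1 can be dropped for $L^2$ potentials, as it can for smooth ones.

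Let us describe the difficulty. The scale invariant space for $A$ is $L^n$. Below this exponent the magnetic term is not a perturbation of the Laplacian, and unique continuation fails for general first order terms \cite{KT}. One therefore cannot expect an ordinary Carleman estimate. Moreover, there is in general only one limiting Carleman weight, namely $t$, so one cannot average over rotations as in \cite{HT,Hab}.

We count dimensions instead. For every $\varepsilon>0$, the Carleman estimate with parameter $\tau$ turns out to hold on a subspace of codimension $\varepsilon\tau^{n-2}$. On the other hand, the transversal eigenfunctions with frequencies in $[\tau,\tau+1)$ supply, on average, a constant times $\tau^{n-2}$ quasimodes. Most of their linear combinations can thus be corrected to exact solutions, and a trace eliminates the exceptional ones.

The closest earlier work at this level of regularity is \cite{CJLT}, where averaged trace ideal estimates give uniqueness for $W^{1,2}$ conductivities in Euclidean domains. We also use the weights of \cite{HT}, the shifted periodic problem of \cite{Hae}, transversal eigenfunction expansions as in \cite{KSU}, and Rumin's method \cite{Ru} for estimates of Cwikel type. The transport equation on the whole sphere bundle is studied in \cite{Sa}.

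Section \ref{s2} contains the Carleman estimate. In Section \ref{s3} we construct the solutions and pass to the high frequency limit. The magnetic field is recovered in Section \ref{s4}, and the electric potential and the boundary values of the gauge in Section \ref{s5}.

\section{Carleman estimates on subspaces of small codimension}\label{s2}

Embed $(M_0,g_0)$ in a closed manifold $(N,g_0)$ of dimension $n-1$, and give $\R\times N$ the product metric. In this section $A$ and $q$ are compactly supported in $\R\times N$, with $A\in L^2$ and $\Im A,q\in L^\infty$. We shall use that $C_0^\infty$ is dense in $H_A=H_{\bar A}$; this follows from \cite[Theorem 7.22]{LL} by a partition of unity.

Fix $W\in L^2_{\rm loc}$ with $W\ge1+|A|$. Write $\|\cdot\|$ for $L^2$ norms, and for $\tau\ge1$ put
\[
\|w\|_A^2=\|d_Aw\|^2+\tau^2\|w\|^2,\qquad
\nn w^2=\int\min(W,\tau)\big(|w|^2+\tau^{-2}|d_Aw|^2\big).
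\]
For large $\tau$, replacing $A$ by $\bar A$ or $\Re A$ changes these norms by at most a factor $2$. Let $\|\cdot\|_*$ be the norm of the antidual $H_A^*$ of $(H_A,\|\cdot\|_A)$. For $\kappa\in\C$, the operator $P_\kappa=e^{-\kappa t}L_{A,q}e^{\kappa t}:H_A\to H_A^*$ is defined by
\begin{equation}\label{form}
(P_\kappa u,v)=\int\Big(\big\langle d_Au+\kappa u\,dt,\overline{d_{\bar A}v-\bar\kappa v\,dt}\big\rangle+qu\bar v\Big).
\end{equation}

\begin{prop}\label{carleman}
Let $a,\varepsilon>0$. There is $C$ such that, for all large $\tau$ and either sign, the space of $w\in H_A(\R\times N)$ supported in $|t|\le a$ has a subspace of codimension at most $\varepsilon\tau^{n-2}$ on which
\[
\nn w\le C\|P_{\pm\tau}w\|_*.
\]
\end{prop}

We first work on the closed manifold $Y=(\R/\ell\mathbb Z)\times N$, $0<\ell\le1$, with $A,q,W$ as above but defined on $Y$. How large $\tau$ must be is allowed to depend on all these data.

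Call a family of operators between Hilbert spaces \emph{negligible} if, for each $\delta>0$ and all large $\tau$, it is the sum of an operator of norm at most $\delta$ and one of rank at most $\delta\tau^{n-2}$. Equivalently, it has norm at most $\delta$ on a closed subspace of codimension at most $\delta\tau^{n-2}$. This class is stable under sums, adjoints, and composition with uniformly bounded operators.

For a constant $\Lambda\ge4$, let $\Pi$ be the spectral projection of $H_0=-\Delta_Y$ onto $[0,\Lambda^2\tau^2]$. Our first lemma compares magnetic energy with ordinary frequency.

\begin{lem}\label{high}
The map $\tau(1-\Pi):H_A\to L^2$ is the sum of an operator of norm at most $3\Lambda^{-1/2}$ and a negligible one.
\end{lem}

\begin{proof}
For a real $1$-form $B\in L^2$, let $\mathcal H_B=d_B^*d_B$ be the self-adjoint operator with form domain $H_B$. We claim that for smooth real $B'$ and $0<s\le1$,
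\begin{equation}\label{heat}
\|e^{-s\mathcal H_B}-e^{-s\mathcal H_{B'}}\|_{\rm HS}^2\le C_Ys^{1-n/2}\|B-B'\|^2.
\end{equation}
Suppose first that $B$ is smooth, and put $\beta=B-B'$. By the Feynman--Kac--It\^o formula \cite{Gun}, the heat kernel of $\mathcal H_B$ is $k_B=k_0\,\mathbb E\exp(i\int B)$. Here the Stratonovich integral is taken along the Brownian bridge, and it is linear in $B$. Therefore
\[
|k_B-k_{B'}|^2\le k_0^2\,\mathbb E\big|e^{i\int\beta}-1\big|^2=2k_0(k_0-\Re k_\beta).
\]
Choose a real orthonormal eigenbasis $f_j$ of $H_0$, with eigenvalues $E_j$. Then $\|d_\beta f_j\|^2=E_j+\|\beta f_j\|^2$. By Jensen's inequality the left side of \eqref{heat} is at most
\begin{align*}
2\sum_je^{-sE_j}\big(e^{-sE_j}-(e^{-s\mathcal H_\beta}f_j,f_j)\big)
&\le2\sum_je^{-2sE_j}\big(1-e^{-s\|\beta f_j\|^2}\big)\\
&\le2s\int|\beta(x)|^2k_0(2s,x,x)\,dx.
\end{align*}
This gives \eqref{heat} for smooth $B$.

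In general take smooth $B_l\to B$ in $L^2$, and let $u_l=(\mathcal H_{B_l}+1)^{-1}f$. The pairs $(u_l,d_{B_l}u_l)$ are bounded in $L^2$, and every weak limit has the form $(u,d_Bu)$. Testing with smooth functions gives $u=(\mathcal H_B+1)^{-1}f$. The squared norms $(f,u_l)$ converge to $(f,u)$, so the convergence is strong. Hence the semigroups converge strongly, and \eqref{heat} follows by lower semicontinuity.

Now take $B=\Re A$ and $s=\Lambda^{-1}\tau^{-2}$. For smooth $B'$, Duhamel's formula gives $\|e^{-s\mathcal H_{B'}}-e^{-sH_0}\|=O(\sqrt s)$. Since $\|B-B'\|$ can be arbitrarily small, \eqref{heat} shows that $e^{-s\mathcal H_B}-e^{-sH_0}$ is negligible. It remains to note that
\[
\tau\|(1-e^{-s\mathcal H_B})w\|\le\tau\sqrt s\,\|d_Bw\|\le2\Lambda^{-1/2}\|w\|_A,\qquad
\|(1-\Pi)e^{-sH_0}\|\le e^{-\Lambda}.\qedhere
\]
\end{proof}

Let $D=\sqrt{-\Delta_{g_0}}$, with an orthonormal eigenbasis $D\psi_k=\nu_k\psi_k$ on $N$. The spectral cluster bound of \cite{Ho} gives, for $j\ge0$,
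\begin{equation}\label{cluster}
\sum_{j\le\nu_k<j+1}\big(|\psi_k(x)|^2+(1+j)^{-2}|d\psi_k(x)|^2\big)\le C(1+j)^{n-2}.
\end{equation}
The bound for the gradients follows from that for the functions by applying $\|df\|_\infty\le C((1+j)\|f\|_\infty+(1+j)^{-1}\|\Delta f\|_\infty)$ to elements of the cluster.

Put $\kappa=\tau+i\pi/\ell$, $\mu=4\tau^2$, and $P=P_\kappa$ on $Y$. Let $P^0$ be the same operator with $A=0$ and $q=0$. It is diagonal in the basis $e=\ell^{-1/2}e^{i\sigma t}\psi_k$, $\sigma\in(2\pi/\ell)\mathbb Z$, with eigenvalues
\[
p=\nu_k^2-(\tau+i\sigma')^2,\qquad \sigma'=\sigma+\pi/\ell.
\]
Operators diagonal in this basis will be called multipliers. Define
\[
\lambda=|\nu_k-\tau+i\sigma'|\ge\pi/\ell,\qquad m=|p/(p+\mu)|^{-1/2}.
\]
Since $|p+\mu|\asymp\nu_k^2+\sigma'^2+\tau^2$, we have
\begin{equation}\label{m}
m^2\asymp\max(1,\tau/\lambda),
\end{equation}
with absolute constants. For large $\tau$ it follows that $\|m\|\le C\tau^{1/2}$ and $\|m(1-\Pi)\|\le C$, again with absolute constants. On the range of $\Pi$ we have $\lambda\le(2\Lambda+2)\tau$ and $m^2\le C_\Lambda\tau/\lambda$. We write $\cD u=(u,\tau^{-1}du)$.

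\begin{lem}\label{low}
Let $Q$ be a multiplier with $|Q|\le2m\Pi$.

\emph{(i)} The operator $\tau^{-1}W\cD Q$ is negligible.

\emph{(ii)} Let $K,\delta>0$. The operator $\tau^{-1/2}W^{1/2}\cD Q$ has norm at most $C(K\ell)^{1/2}+\delta$ on a subspace of codimension at most
\[
C\delta^{-4}\tau^{n-2}\int_{W>K}W^2.
\]
Here $C$ depends only on $N$ and $\Lambda$.
\end{lem}

\begin{proof}
There are at most $2E\ell/\pi$ values of $\sigma$ with $|\sigma'|\le E$. Hence \eqref{cluster} gives $\sum_{\lambda\le E}|\cD\Pi e(x)|^2\le CE^2\tau^{n-2}$, uniformly in $\ell$. Summing dyadically, we get
\begin{equation}\label{density}
\sum_{\lambda\le E}|\cD Qe(x)|^2\le CE\tau^{n-1},\qquad E>0.
\end{equation}
Split $W=W_0+W_1$ with $W_1=W1_{W>K}$. Then $\|\tau^{-1}W_0\cD Q\|\le CK\tau^{-1/2}$, while \eqref{density} with $E=(2\Lambda+2)\tau$ gives
\[
\|\tau^{-1}W_1\cD Q\|_{\rm HS}^2\le C\tau^{n-2}\|W_1\|^2.
\]
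As $K$ is arbitrary, (i) follows.

In (ii), the part with $W_0$ has norm at most $C(K\ell)^{1/2}$, because $\lambda\ge\pi/\ell$. Suppose that the part with $W_1$ has $J$ singular values exceeding $\delta$, with orthonormal singular vectors $f_1,\dots,f_J$. Put $u_i=\tau^{-1/2}Qf_i$ and $\rho=\sum_i|\cD u_i|^2$. Let $u_i^E$ be the part of $u_i$ where $\lambda>E$. Then
\[
\int_0^\infty\|\cD u_i^E\|^2\,dE\le C\sum_e\lambda|(u_i,e)|^2\le C.
\]
By Bessel's inequality and \eqref{density}, $\sum_i|\cD(u_i-u_i^E)|^2\le CE\tau^{n-2}$ pointwise. The triangle inequality now gives, as in \cite{Ru},
\[
CJ\ge\int_Y\int_0^\infty\big(\rho^{1/2}-(CE\tau^{n-2})^{1/2}\big)_+^2\,dE\,dx=c\,\tau^{2-n}\|\rho\|^2.
\]
Thus $J\delta^2\le\int W_1\rho\le C\|W_1\|(J\tau^{n-2})^{1/2}$, which proves (ii).
\end{proof}

\begin{lem}\label{slab}
There are $c_0,C_0>0$, depending only on $N$, with the following property. If $K\ell\le c_0$ and $\varepsilon'>0$, then for all large $\tau$ the estimate $\nn w\le C_0\|Pw\|_*$ holds on a subspace of $H_A(Y)$ of codimension at most
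\[
\Big(C_0\int_{W>K}W^2+\varepsilon'\Big)\tau^{n-2}.
\]
\end{lem}

\begin{proof}
By \eqref{form},
\[
\Re((P+\mu)w,w)=\|d_Aw\|^2+3\tau^2\|w\|^2+O(\tau^{-1})\|w\|_A^2.
\]
So $R=(P+\mu)^{-1}:H_A^*\to H_A$ exists and has norm at most $2$. Put $R_0=(P^0+\mu)^{-1}$ and
\[
S=\mu\,m(R-R_0)m:L^2\to L^2.
\]
We shall show that $S$ has norm at most $1/2$ on a subspace of the stated codimension.

Let $V=P-P^0$. For smooth $u$ and $v\in H_A$,
\[
(Vu,v)=\int\Big(\big\langle iAu,\overline{d_{\bar A}v-\bar\kappa v\,dt}\big\rangle-i\langle du+\kappa u\,dt,A\rangle\bar v+qu\bar v\Big),
\]
first for smooth $v$ and then by density. Consequently, for large $\tau$ and smooth $u,v$,
\begin{equation}\label{V}
\|Vu\|_*\le C\|W\cD u\|,\qquad
|(Vu,v)|\le C\tau\int W|\cD u||\cD v|+\int W^2|u||v|,
\end{equation}
with an absolute constant $C$. The same bounds hold for $V'=P^*-(P^0)^*$. Set
\[
Q=\mu R_0m\Pi,\qquad G=\tau^{-1}VQ,\qquad G'=\tau^{-1}V'Q^*.
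\]
We have $|Q|\le2m\Pi$, so $G,G':L^2\to H_A^*$ are negligible by \eqref{V} and Lemma \ref{low}(i). The resolvent identity on smooth functions reads
\begin{equation}\label{res}
\mu Rm\Pi=Q-\tau RG,\qquad \mu R^*m\Pi=Q^*-\tau R^*G'.
\end{equation}

Consider the four blocks of $S$. By Lemma \ref{high} and the bound $\|\mu R_0(1-\Pi)\|\le C\Lambda^{-2}$, the block $(1-\Pi)S(1-\Pi)$ is the sum of a negligible operator and one of norm at most $C\Lambda^{-1/2}$, with $C$ absolute. We fix $\Lambda$ so that this is at most $1/8$.

The block $(1-\Pi)S\Pi=-m(1-\Pi)(\tau R)G$ is negligible, since $\tau R:H_A^*\to L^2$ has norm at most $2$. Taking adjoints treats $\Pi S(1-\Pi)$.

For the last block, \eqref{res} gives
\[
(\Pi S\Pi f,h)=-\mu^{-1}(VQf,Q^*h)+\tfrac14(Gf,R^*G'h).
\]
By \eqref{V}, this is bounded in modulus by
\begin{multline*}
C\|\tau^{-1/2}W^{1/2}\cD Qf\|\,\|\tau^{-1/2}W^{1/2}\cD Q^*h\|\\
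+\|\tau^{-1}WQf\|\,\|\tau^{-1}WQ^*h\|+\|Gf\|_*\|G'h\|_*.
\end{multline*}
Apply Lemma \ref{low} with $c_0$ and $\delta$ small, depending only on $N$. The last expression is then at most $\frac18\|f\|\|h\|$ when $f$ and $h$ are restricted to subspaces with codimension of the stated form. This proves the assertion about $S$. We may also require that $G$, $\tau^{-1}W\cD Q$ and $\tau^{-1/2}W^{1/2}\cD Q$ have norm at most $1$ on the resulting subspace.

Let $w\in H_A$ be such that $f=m^{-1}w$ lies in this subspace. Since $(1-\mu R)w=RPw$,
\[
\big(m(1-\mu R_0)m-S\big)f=mRPw.
\]
The multiplier $m(1-\mu R_0)m$ is unitary by the definition of $m$. Hence
\begin{equation}\label{f}
\tau^{1/2}\|f\|\le2\tau^{1/2}\|mRPw\|\le C\|Pw\|_*.
\end{equation}
By \eqref{res} we can write $w=RPw+\mu Rmf=Qf+w'$, where
\[
w'=RPw+\mu Rm(1-\Pi)f-\tau RGf.
\]
Thus $\nn{w'}\le\tau^{-1/2}\|w'\|_A\le C\|Pw\|_*+C\tau^{1/2}\|f\|$. Also
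\[
\nn{Qf}^2\le2\|W^{1/2}\cD Qf\|^2+2\tau^{-1}\|WQf\|^2\le4\tau\|f\|^2.
\]
Together with \eqref{f}, these bounds prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{carleman}]
By the reflection $t\mapsto-t$ it suffices to treat $P_\tau$. Choose $K$ so that
\[
5C_0\int_{\{W>K,\ |t|\le a+1\}}W^2<\varepsilon/2,
\]
and let $\ell=\min(1,c_0/K)$. Put $t_j=-a+j\ell/5$ and $I_j=[t_j,t_{j+1}]$, and let $J$ be the first index with $t_J\ge a$. Denote by $w_j$ the norm $\nn w$ taken over $I_j\times N$. Then $w_{-1}=w_J=0$.

For $0\le j<J$, identify the two ends of $[t_{j-2},t_{j+3}]\times N$ to obtain a copy of $Y$. Choose $\chi_j\in C_0^\infty((t_{j-1},t_{j+2}))$ equal to $1$ on $[t_j,t_{j+1}+\ell/10]$. For a fixed $s>0$, apply Lemma \ref{slab}, with $\tau+s$ in place of $\tau$, to $\omega\chi_jw$, where $\omega=e^{-(s+i\pi/\ell)(t-t_{j+1})}$. We have
\[
P_{\tau+s+i\pi/\ell}(\omega\chi_jw)=\omega\chi_jP_\tau w+\omega[P_\tau,\chi_j]w,
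\]
and
\[
([P_\tau,\chi_j]w,v)=\int\Big(\big\langle w\,d\chi_j,\overline{d_{\bar A}v-\tau v\,dt}\big\rangle-\langle d_Aw+\tau w\,dt,d\chi_j\rangle\bar v\Big).
\]
Now $|\omega|\ge1$ on $I_j$, while $|\omega|\le e^{-s\ell/10}$ on $I_{j+1}\cap\supp d\chi_j$. For $\tau$ large depending on $s$, we therefore obtain
\[
w_j\le Ce^{-s\ell/10}w_{j+1}+C(s)\big(w_{j-1}+\|P_\tau w\|_*\big),
\]
with $C$ independent of $s$, provided that $\omega\chi_jw$ lies in the subspace of Lemma \ref{slab}.

Write $\eta_j$ and $C_j$ for these two coefficients when $s=s_j$. Choose $s_{J-1},s_{J-2},\dots,s_0$, in this order, so that $C_j\eta_{j-1}\le1/4$. Induction on $j$ gives
\[
w_j\le2\eta_jw_{j+1}+C_j'\|P_\tau w\|_*.
\]
Since $w_J=0$, the required estimate follows. Almost every point lies in at most five of the slabs. If $\varepsilon'$ is small and $\tau$ is large, we have therefore imposed at most $\varepsilon\tau^{n-2}$ linear conditions on $w$.
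\end{proof}

\section{Complex geometric optics solutions}\label{s3}

Choose $a>0$ and an open set $\mathcal U\Subset M_0^0$ such that $M\subset\Omega=(-a,a)\times\mathcal U$. From now on all potentials are compactly supported in $\Omega$, and solutions in $\Omega$ belong to $H_A(\Omega)$. For each magnetic potential $A$ we fix $1$-forms $A_l\in C_0^\infty(\Omega)$ with $\|A-A_l\|\le4^{-l}$, and set $W=1+|A|+\sum_l2^l|A-A_l|$. Then $W\in L^2_{\rm loc}$ and
\begin{equation}\label{dom}
|A-A_l|\le2^{-l}W.
\end{equation}
For $-A$ and $\bar A$ we use $-A_l$ and $\bar A_l$. When two potentials are present we add their functions $W$.

Let $\mathcal Z=[-a,a]\times SN$, with the product of Lebesgue and Liouville measure, and identify $SN$ with $S^*N$. Let $X$ be the geodesic vector field. Writing $A=A_t\,dt+A'$, put
\[
Z=\p_t+iX,\qquad A(\zeta)=A_t+iA'(\theta),\qquad (t,x,\theta)\in\mathcal Z.
\]

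\begin{defn}
An amplitude for $A$ is a limit in $L^4(\mathcal Z)$ of functions $b_l\in C^\infty(\mathcal Z)$ satisfying $(Z+iA_l(\zeta))b_l=0$ over $\Omega$.
\end{defn}

For an integer $\tau$, let $\cE_\tau$ be the span of the $\psi_k$ with $\tau\le\nu_k<\tau+1$. For operators $K_\tau$ from $\cE_\tau$ to Hilbert spaces, define
\[
\Av(K_\tau)=\limsup_{T\to\infty}T^{1-n}\sum_{T\le\tau<2T}\|K_\tau\|_{\rm HS}^2,
\]
where $T$ runs through the integers.

\begin{lem}\label{weyl}
Let $B(t)$ and $\tilde B(t)$, $|t|\le a$, be smooth families of classical pseudodifferential operators of order zero on $N$, with principal symbols $b$ and $\tilde b$. There is $c_n>0$ such that for all $h\in L^1([-a,a]\times N)$,
\begin{equation}\label{w1}
\lim_{T\to\infty}T^{1-n}\sum_{T\le\nu_k<2T}\int h\,B\psi_k\,\overline{\tilde B\psi_k}=c_n\int_{\mathcal Z}h\,b\,\overline{\tilde b}.
\end{equation}
Moreover, for $h\in L^2$ and with $C$ independent of $B$ and $h$,
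\begin{equation}\label{w2}
\Av\big(h\,\cD Be^{\pm t(D-\tau)}\big)\le C\int_{\mathcal Z}|hb|^2.
\end{equation}
\end{lem}

\begin{proof}
For smooth $h$, \eqref{w1} is the Weyl law for pseudodifferential operators \cite[Theorem 15.3]{Zw}, integrated in $t$. If $f$ has spectrum in $[0,2T]$, Sobolev interpolation gives $\|Bf\|_\infty\le C_BT^{(n-1)/2}\|f\|$. Equivalently, $\sum_{\nu_k\le2T}|B\psi_k(x)|^2\le C_B^2T^{n-1}$. Thus \eqref{w1} extends to $L^1$ by density.

On $\cE_\tau$, the operators $e^{\pm t(D-\tau)}$, $D-\tau$ and $(1+D)/\tau$ are diagonal and uniformly bounded. So \eqref{w2} follows by applying \eqref{w1} to $B$, $\p_tB$, and the components of $d_xB(1+D)^{-1}$. The term with $\p_tB$ carries a factor $\tau^{-1}$ and disappears in the limit.
\end{proof}

Let $b=\lim b_l$ be an amplitude for $A$, and let $c=\lim c_l$ be one for $-A$. Choose families $B_l(t)$ and $\tilde B_l(t)$ with principal symbols $b_l$ and $\bar c_l$. On $\cE_\tau$ define
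\[
U=B_l(t)e^{t(D-\tau)},\qquad \tilde U=\tilde B_l(t)e^{-t(D-\tau)}.
\]

\begin{prop}\label{cgo}
Let $\varepsilon>0$. For each $l$ and all large $\tau$ there are linear maps $\mathcal R,\tilde{\mathcal R}:\cE_\tau\to H_A(\R\times N)$ such that
\[
u_\psi=e^{\tau t}(U+\mathcal R)\psi,\qquad v_\psi=e^{-\tau t}(\tilde U+\tilde{\mathcal R})\psi
\]
solve $L_{A,q}u=0$ and $L_{\bar A,\bar q}v=0$ in $\Omega$, respectively, for $\psi$ in subspaces of codimension at most $\varepsilon\tau^{n-2}$. Moreover,
\[
\Av(\tau^{-1}\mathcal R)+\Av(\tau^{-1}\tilde{\mathcal R})\le C_\varepsilon4^{-l},
\]
where the target norm is $\|\cdot\|_A$ and $C_\varepsilon$ is independent of $l$.
\end{prop}

\begin{proof}
The principal symbol of $[D^2,B_l]$ is $-2i|\xi|Xb_l$. Therefore, for $\psi\in\cE_\tau$,
\begin{equation}\label{quasi}
L_{A_l,q}B_le^{tD}\psi=\big(-2S_l(t)D+O_l(1)\big)e^{tD}\psi.
\end{equation}
Here $S_l$ has order zero and principal symbol $(Z+iA_l(\zeta))b_l$, and $O_l(1)$ is bounded on $L^2(N)$. Let $P_\tau^l$ be the conjugated operator with $A_l$ in place of $A$. Since the symbol of $S_l$ vanishes over $\Omega$, Lemma \ref{weyl} gives $\Av(\tau^{-1}1_\Omega P_\tau^lU)=0$.

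For smooth $u$ and $w\in C_0^\infty(\Omega)$,
\[
((P_\tau-P_\tau^l)u,w)=i\int\big\langle A-A_l,\ u\,\overline{(d_{\bar A}w-\tau w\,dt)}-\bar w\,(d_{A_l}u+\tau u\,dt)\big\rangle.
\]
Use \eqref{dom}, the Cauchy--Schwarz inequality, and $W^2/\min(W,\tau)\le W+W^2/\tau$. For $\tau$ large depending on $l$, the last integral is bounded by
\[
C\tau2^{-l}\big\|(W+W^2/\tau)^{1/2}\cD u\big\|_{L^2(\Omega)}\nn w.
\]
Let $F_\tau\psi$ be the functional $w\mapsto(P_\tau U\psi,w)$, viewed in the antidual of $(C_0^\infty(\Omega),\nn\cdot)$. By \eqref{w2}, the term $W^2/\tau$ disappears in the limit, and
\begin{equation}\label{resid}
\Av(\tau^{-1}F_\tau)\le C4^{-l}\int_{\mathcal Z}W|b_l|^2\le C'4^{-l}\|b_l\|_{L^4}^2\le C''4^{-l}.
\end{equation}

The adjoint $P_\tau^*$ is the operator $P_{-\tau}$ for $(\bar A,\bar q)$. By Proposition \ref{carleman}, we have $\nn w\le C_\varepsilon\|P_\tau^*w\|_*$ on a subspace $\mathcal W\subset C_0^\infty(\Omega)$ of codimension at most $\varepsilon\tau^{n-2}$. The Riesz theorem, applied on the closure of $P_\tau^*\mathcal W$, gives $\mathcal R\psi\in H_A$ depending linearly on $\psi$, with
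\[
\|\mathcal R\psi\|_A\le C_\varepsilon\|F_\tau\psi\|,\qquad (P_\tau(U+\mathcal R)\psi,w)=0\quad\text{for }w\in\mathcal W.
\]
Requiring the same equation on a complement of $\mathcal W$ imposes at most $\varepsilon\tau^{n-2}$ conditions on $\psi$. The bound for $\mathcal R$ follows from \eqref{resid}.

For $v_\psi$, the analogue of \eqref{quasi} is $L_{\bar A_l,\bar q}\tilde B_le^{-tD}=(2\tilde S_lD+O_l(1))e^{-tD}$, where $\tilde S_l$ has principal symbol $\overline{(Z-iA_l(\zeta))c_l}$. The rest of the argument is unchanged, with the opposite sign in Proposition \ref{carleman}.
\end{proof}

We can now pass from solutions to amplitudes. Let $\mathcal S_1$ and $\mathcal S_2$ be the spaces of solutions in $\Omega$ of $L_{A^{(1)},q^{(1)}}u=0$ and $L_{\bar A^{(2)},\bar q^{(2)}}v=0$.

\begin{prop}\label{limit}
Let $b$ be an amplitude for $A^{(1)}$, and let $c$ be one for $-A^{(2)}$.

\emph{(i)} Let $\chi\in C_0^\infty(\Omega,\R)$, with $A^{(1)}=0$ near $\supp d\chi$. If
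\begin{equation}\label{flux}
\int\big(2\langle d\chi,du\rangle+u\Delta\chi\big)\bar v=0\qquad\text{on }\mathcal S_1\times\mathcal S_2,
\end{equation}
then $\int_{\mathcal Z}(Z\chi)bc=0$.

\emph{(ii)} Let $f\in L^\infty(\Omega)$, extended by zero. If the form $\int fu\bar v$ has finite rank on $\mathcal S_1\times\mathcal S_2$, then $\int_{\mathcal Z}fbc=0$.
\end{prop}

\begin{proof}
In case (i) put
\[
h=Z\chi,\qquad \mathcal T=\p_t\chi+\tau^{-1}\langle d\chi,d\,\cdot\rangle+(2\tau)^{-1}\Delta\chi.
\]
In case (ii) put $h=\mathcal T=f$. In both cases $\|\mathcal Tw\|\le C\tau^{-1}\|w\|_{A^{(1)}}$.

Fix $\varepsilon$ and $l$. Take $U,\mathcal R$ from Proposition \ref{cgo} for the first pair of potentials, and $\tilde U,\tilde{\mathcal R}$ for the second. Regard them as maps into $L^2(\Omega)$, and consider the operators on $\cE_\tau$ given by
\[
\cM=(\tilde U+\tilde{\mathcal R})^*\mathcal T(U+\mathcal R),\qquad \cM_0=\tilde U^*\mathcal TU.
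\]
By hypothesis, $\operatorname{rank}\cM\le2\varepsilon\tau^{n-2}+O(1)$. If $\pi$ is the orthogonal projection onto the range of $\cM$, then $\cM_0=\pi\cM_0+(1-\pi)(\cM_0-\cM)$. Hence
\begin{equation}\label{trace}
|\tr\cM_0|\le(\operatorname{rank}\cM)^{1/2}\|\cM_0\|_{\rm HS}+\|\cM-\cM_0\|_{\tr}.
\end{equation}
We sum this over $T\le\tau<2T$, multiply by $T^{1-n}$, and let $T\to\infty$.

Each term of $\cM-\cM_0$ is a product of two Hilbert--Schmidt operators, at least one of which is a remainder. By \eqref{w2} and Proposition \ref{cgo}, the last term of \eqref{trace} contributes at most $C_\varepsilon2^{-l}$.

Up to an operator of norm $O_l(\tau^{-1})$, the operator $\cM_0$ is the compression to $\cE_\tau$ of
\[
\int_{-a}^ae^{-t(D-\tau)}\tilde B_l(t)^*B_l^h(t)e^{t(D-\tau)}\,dt.
\]
In case (i), $B_l^h$ has order zero and principal symbol $hb_l$. In case (ii), $B_l^h=fB_l$. The exponentials cancel in the trace, so the averaged traces converge to $c_n\int hb_lc_l$ by \eqref{w1}.

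Lemma \ref{weyl}, applied to $\tilde B_l^*B_l^h$, also gives
\[
\Av(\cM_0)\le C\|hb_lc_l\|_{L^2(\mathcal Z)}^2.
\]
In case (ii) one proves this first for smooth $f$, and then approximates $f$ in $L^2$, with $l$ fixed, using \eqref{w2}. The right side is bounded uniformly in $l$, since $b_l$ and $c_l$ are bounded in $L^4$.

Thus \eqref{trace} and the Cauchy--Schwarz inequality in $\tau$ yield
\[
\Big|\int_{\mathcal Z}hb_lc_l\Big|\le C\varepsilon^{1/2}+C_\varepsilon2^{-l},
\]
with $C$ independent of $\varepsilon$ and $l$. Let $l\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\section{Determining the magnetic field}\label{s4}

Assume now that the Cauchy data agree. We first remove the conformal factor. Let $\tilde g=dt^2+g_0$, write $g=\varrho^{4/(n-2)}\tilde g$, and replace $u,v$ by $\varrho u,\varrho v$. Since $\bar v\,d_Au+u\,\overline{d_{\bar A}v}=d(u\bar v)$, integration by parts in $W^{1,1}$ transforms the equation into the one for
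\[
\big(\tilde g,\ A,\ \varrho^{4/(n-2)}q+\varrho^{-1}\Delta_{\tilde g}\varrho\big).
\]
The Cauchy data change by an invertible map independent of $A$ and $q$. So we may assume that $g=\tilde g$, and we extend all potentials by zero outside $M$.

Given $u\in\mathcal S_1$, replace $u|_M$ by a solution for $(A^{(2)},q^{(2)})$ with the same Cauchy data, and call the resulting function $u_2$. Equality of the boundary values shows that $du_2$ has no singular part on $\p M$, so $u_2\in H_{A^{(2)}}(\Omega)$. Equality of the Neumann data then gives
\begin{equation}\label{glue}
L_{A^{(2)},q^{(2)}}u_2=0\ \text{ in }\Omega,\qquad u_2=u\ \text{ in }\Omega\setminus M.
\end{equation}
Fix $\chi\in C_0^\infty(\Omega,\R)$ equal to $1$ near $M$. By density, compactly supported elements of the energy space are admissible test functions. For $v\in\mathcal S_2$ we thus have
\[
0=\fb_{A^{(2)},q^{(2)}}(u_2,\chi v)-\fb_{A^{(2)},q^{(2)}}(\chi u_2,v)=\int\langle d\chi,\bar v\,du-u\,d\bar v\rangle.
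\]
After an integration by parts, this is \eqref{flux}.

Next we construct amplitudes. The map $(r,\gamma)\mapsto(\gamma(r),\dot\gamma(r))$, for $\gamma\in\mathcal G$ and $0<r<r_\gamma$, is a diffeomorphism onto an open subset of $SN$. In these coordinates Liouville measure is $dr\,d\gamma$, and $Z=2\p_{\bar z}$ with $z=t+ir$.

Cover $\mathcal G$ by countably many relatively compact open sets $\Gamma$, each so small that there is $\eta\in C_0^\infty((0,\inf_\Gamma r_\gamma))$ which equals $1$ near all $r$ with $\gamma(r)\in\overline{\mathcal U}$, $\gamma\in\Gamma$. Put $\Sigma=[-a,a]\times\supp\eta$. By Fubini's theorem, the sets
\[
\Gamma_K=\Big\{\gamma\in\Gamma:\ \int_\Sigma W(t,\gamma(r))^2\,dt\,dr\le K^2\Big\}
\]
exhaust $\Gamma$ up to a null set as $K\to\infty$.

For fixed $\gamma$, regard $A(\zeta)$ as a function on $\C$ supported in $\Sigma$, and set
\[
\Phi_A=(2\pi z)^{-1}*A(\zeta),\qquad\text{so that}\quad Z\Phi_A=A(\zeta).
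\]

\begin{lem}\label{amp}
Let $\beta$ be a bounded measurable function on $\Gamma$ vanishing outside $\Gamma_K$, and let $k\ge0$ be an integer. Then $\beta(\gamma)\eta(r)z^ke^{-i\Phi_A}$, extended by zero, is an amplitude for $A$.
\end{lem}

\begin{proof}
For $\alpha$ supported in $\Sigma$ and $p\ge2$, Young's inequality gives
\[
\|z^{-1}*\alpha\|_{L^p(\Sigma)}\le C\sqrt p\,\|\alpha\|_{L^2}.
\]
Sum the exponential series and use \eqref{dom}. We find that $e^{|\Phi_A|}$ and $e^{|\Phi_{A_l}|}$ are bounded in $L^8(\Sigma)$, and that $\Phi_{A_l}\to\Phi_A$ in $L^8(\Sigma)$, uniformly for $\gamma\in\Gamma_K$. Hence $e^{-i\Phi_{A_l}}\to e^{-i\Phi_A}$ in $L^4(\Sigma\times\Gamma_K)$.

For each $l$, the function $\Phi_{A_l}$ is smooth and bounded on $\Sigma\times\Gamma$. We can therefore choose $\beta_l\in C_0^\infty(\Gamma)$ with $\|(\beta_l-\beta)e^{-i\Phi_{A_l}}\|_{L^4(\Sigma\times\Gamma)}\le2^{-l}$. The functions $b_l=\beta_l\eta z^ke^{-i\Phi_{A_l}}$ have the required properties, because $\eta=1$ over $\Omega$.
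\end{proof}

Put $\tilde A=A^{(1)}-A^{(2)}$. The next proposition does not use Assumption 1.

\begin{prop}\label{moments}
For almost every $\gamma\in\mathcal G$ and every integer $k\ge0$,
\begin{equation}\label{mom}
\int_0^{r_\gamma}\!\!\int_\R\big(\tilde A_t+i\tilde A'(\dot\gamma(r))\big)(t,\gamma(r))\,(t+ir)^k\,dt\,dr=0.
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition \ref{limit}(i) with
\[
b=\beta\eta z^ke^{-i\Phi_{A^{(1)}}},\qquad c=1_{\Gamma_K}\eta e^{i\Phi_{A^{(2)}}}.
\]
Since $\beta$, $K$ and $\Gamma$ are arbitrary, for almost every $\gamma$ we obtain
\[
\int_\C(Z\chi_\gamma)\,z^ke^{-i\Phi_{\tilde A}}\,dt\,dr=0,\qquad k\ge0,
\]
where $\chi_\gamma(t,r)=\chi(t,\gamma(r))$ is extended by zero.

The function $\Phi_{\tilde A}$ is holomorphic outside $\supp\tilde A(\zeta)$ and vanishes at infinity, and $\chi_\gamma=1$ near that support. We may therefore replace $\chi_\gamma$ by a radial cutoff equal to $1$ on a large disc. This shows that all coefficients of negative powers in the Laurent series of $e^{-i\Phi_{\tilde A}}$ at infinity vanish. Thus $e^{-i\Phi_{\tilde A}}=1$ near infinity, and hence $\Phi_{\tilde A}=0$ there. Expanding the Cauchy kernel gives \eqref{mom}.
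\end{proof}

The following induction is a version, in terms of moments, of an argument used in \cite{DKLS,Ce,KU2}.

\begin{prop}\label{exact}
Under Assumption 1, $\tilde A=d\varphi$ for some $\varphi\in H^1$ with compact support in $\Omega$ and with $\Im\varphi\in L^\infty$.
\end{prop}

\begin{proof}
Let $f_k=\int t^k\tilde A_t\,dt$ and $\alpha_k=\int t^k\tilde A'\,dt$. We claim that there are $p_k\in H_0^1(M_0)$, with $p_{-1}=0$, such that
\begin{equation}\label{ind}
f_k=-kp_{k-1},\qquad\alpha_k=dp_k.
\end{equation}
Any such $p_k$ vanishes in a collar of $\p M_0$, since its differential does. It is also absolutely continuous along almost every $\gamma\in\mathcal G$.

Assume \eqref{ind} for all indices less than $k$. Expanding \eqref{mom} gives
\[
\sum_{j=0}^k\binom kj\int_0^{r_\gamma}(ir)^{k-j}\big(f_j+i\alpha_j(\dot\gamma)\big)\,dr=0.
\]
For $j<k$, integration by parts yields
\[
i\int(ir)^{k-j}\alpha_j(\dot\gamma)\,dr=(k-j)\int(ir)^{k-j-1}p_j\,dr.
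\]
Since $\binom kj(k-j)=\binom k{j+1}(j+1)$, this cancels the term containing $f_{j+1}$ whenever $j+1<k$. What remains is $I(f_k+kp_{k-1},i\alpha_k)=0$. Assumption 1 now gives \eqref{ind} for the index $k$.

Define $\varphi(t,x)=\int_{-\infty}^t\tilde A_t(s,x)\,ds$. Because $f_0=0$, this is an $L^2$ function with compact support in $\Omega$. Its moments are $\int t^k\varphi\,dt=-f_{k+1}/(k+1)=p_k$. So all moments in $t$ of the compactly supported distribution $d_x\varphi-\tilde A'$ vanish, and hence $d\varphi=\tilde A$. Finally, $\Im\varphi$ is bounded, since it has compact support and bounded differential.
\end{proof}

In particular $dA^{(1)}=dA^{(2)}$.

\section{Determining the electric potential and completing the proof of Theorem \ref{thm2}}\label{s5}

It remains to recover $q$ and to show that $e^{i\varphi}=1$ on all of $\p M$. The latter is not automatic when the complement of $M$ is disconnected. In \cite{KU2} the construction of the gauge relies on unique continuation, which is not available here. The following lemma serves both purposes.

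\begin{lem}\label{complete}
Let Assumption 1 hold. Let $A,q,q'$ be potentials as in Section \ref{s3}, and let $f\in L^\infty$ have compact support in $\Omega$. Suppose that the form $\int fu\bar v$ has finite rank on the solutions in $\Omega$ of $L_{A,q}u=0$ and $L_{\bar A,\bar q'}v=0$. Then $f=0$.
\end{lem}

\begin{proof}
Apply Proposition \ref{limit}(ii) with $b=\beta\eta z^ke^{-i\Phi_A}$ and $c=1_{\Gamma_K}\eta e^{i\Phi_A}$. The exponentials cancel, so
\[
\iint f(t,\gamma(r))(t+ir)^k\,dt\,dr=0
\]
for all $k\ge0$ and almost every $\gamma\in\mathcal G$. If $\int t^jf\,dt=0$ for all $j<k$, this says that $I(\int t^kf\,dt,0)=0$. By Assumption 1 and induction, all moments of $f$ in $t$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $F=e^{i\varphi}$, with $\varphi$ as in Proposition \ref{exact}. Then $F^{\pm1}\in H^1_{\rm loc}\cap L^\infty$ and $A^{(1)}=A^{(2)}-iF^{-1}dF$. The identities
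\[
d_{A^{(1)}}(F^{-1}u)=F^{-1}d_{A^{(2)}}u,\qquad
d_{\bar A^{(2)}}(\bar F^{-1}v)=\bar F^{-1}d_{\bar A^{(1)}}v
\]
hold for smooth functions, and by density they hold locally on the energy spaces.

Let $u\in\mathcal S_1$, and take $u_2$ as in \eqref{glue}. By these identities, $F^{-1}u_2$ solves the equation with potentials $(A^{(1)},q^{(2)})$. Therefore $w=F^{-1}u_2-u$ has compact support in $\Omega$ and satisfies
\begin{equation}\label{w}
L_{A^{(1)},q^{(2)}}w=(q^{(1)}-q^{(2)})u,\qquad w=(F^{-1}-1)u\ \text{ in }\Omega\setminus M.
\end{equation}
Test the first equation with a solution $v$ of $L_{\bar A^{(1)},\bar q^{(2)}}v=0$, multiplied by a cutoff equal to $1$ near $M\cup\supp w$. We get $\int(q^{(1)}-q^{(2)})u\bar v=0$. Lemma \ref{complete} shows that $q^{(1)}=q^{(2)}$.

By \eqref{w}, the function $w$ now lies in the space $\mathcal K$ of solutions of $L_{A^{(1)},q^{(1)}}w=0$ with compact support in $\Omega$. This space has finite dimension. Indeed, for one fixed large $\tau$, the space $e^{-\tau t}\mathcal K$ meets the subspace of Proposition \ref{carleman} only in zero.

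Put $f=(F^{-1}-1)1_{\Omega\setminus M}$. By the second equation in \eqref{w}, the functions $fu$, $u\in\mathcal S_1$, lie in the finite dimensional space $1_{\Omega\setminus M}\mathcal K$. So the form $\int fu\bar v$ has finite rank, and Lemma \ref{complete} gives $f=0$. Thus $F=1$ almost everywhere outside $M$. Since $F\in H^1_{\rm loc}$, its trace on $\p M$ equals $1$.
\end{proof}

\end{document}
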